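\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Surj}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title[Cohen--Lenstra over a Fixed Finite Field]{Cohen--Lenstra Heuristics for Abelian Varieties over a Fixed Finite Field}
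\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cohen--Lenstra heuristics for simple ordinary principally polarized abelian varieties of dimension $g\to\infty$ over a fixed finite field $\F_q$, provided $q$ exceeds an absolute constant. No limit in $q$ is taken. We obtain the exact limiting distribution of the group of rational points, at all primes simultaneously. We also obtain the refinement of Lipnowski and Tsimerman for \'etale group schemes with a Weil pairing, with all of its moments at odd primes. The main new ingredient is a bound for $\ell$-adic orbital integrals which is uniform in the rank of the group.
\end{abstract}
\maketitle

\section{Introduction}

Cohen and Lenstra \cite{CL} predicted that, for odd $\ell$, the $\ell$-part of the class group of an imaginary quadratic field is isomorphic to $G$ with probability
$$m_{\mathrm{CL}}(G)=\frac1{\#\Aut(G)}\prod_{i\ge1}(1-\ell^{-i}).$$
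Friedman and Washington \cite{FW} made the corresponding prediction for Jacobians over $\F_q$, modelling Frobenius by a large random $\ell$-adic matrix. There $q$ is fixed and the dimension $g$ tends to infinity. For hyperelliptic Jacobians the following is known.
\begin{itemize}
\item The symplectic matrix model is correct if $q\to\infty$ first; see Achter \cite{Ach}.
\item Ellenberg, Venkatesh and Westerland \cite{EVW} let $g\to\infty$ first and $q\to\infty$ afterwards. Lipnowski and Tsimerman \cite{LT1} extended this to \'etale group schemes, and with Sawin \cite{LST} they found the limit law when $\ell\mid q-1$.
\item Landesman and Levy \cite{LL1,LL2} computed the average number of surjections onto a group $H$ when $q$ is large in terms of $H$. Ma \cite{Ma} has sharpened the error term.
\end{itemize}
For a given $q$ these results reach only finitely many moments \cite[Remark 9.0.4]{LL2}, so they do not determine the distribution. To our knowledge, exact limit laws for class groups are available only at primes governed by genus theory, as in the work of Smith \cite{Smi}. Predictions which involve every prime, such as the probability that the group is cyclic, are harder still. For elliptic curves with $q\to\infty$, cyclicity was treated by Vl\u{a}du\c{t} \cite{Vla}.

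In this paper we prove the heuristics in full, with $q$ fixed, for a different family.

\subsection{Abelian varieties}

Let $q$ be a power of $p$. Let $\mathcal A_g$ be the set of isomorphism classes of $g$-dimensional principally polarized abelian varieties over $\F_q$ which are ordinary and simple over $\F_q$. We choose $A\in\mathcal A_g$ with probability inversely proportional to its number of polarized automorphisms.

Some restriction such as simplicity appears to be necessary. Lipnowski and Tsimerman \cite{LT2} showed that, for most $p$, simple varieties form a vanishing proportion of all principally polarized abelian varieties over $\F_p$. Assuming a conjecture on the number of polarizations, they showed that the Cohen--Lenstra heuristics fail for the full family.

\subsection{\'Etale group schemes and the Weil pairing}

We recall the model of \cite[\S3]{LT1}. Fix $\ell\ne p$, a generator of $\Z_\ell(1)$, and a monic $P\in\Z_\ell[t]$ with $\ell\nmid P(0)$. Let $\mathcal E_P$ be the set of isomorphism classes of pairs $(G,\omega)$, where $G$ is a finite $\Z_\ell[F]/P(F)$-module and $\omega\in\wedge^2G$ satisfies $F\omega=q\omega$. Such a pair is an \'etale group scheme over $\F_q$ with a section of $\wedge^2G(1)$.

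The cokernel of $P(\mathrm{Frob})$ on $T_\ell A$, with the image of the Weil pairing, defines a pair $G_P(A)$, which lies in $\mathcal E_P$ if it is finite. The same construction applies to a Haar random element of $\GSp^{(q)}_{2g}(\Z_\ell)$, the set of symplectic similitudes with multiplier $q$. We write $\mu_{P,g}$ for the resulting law.

\subsection{Results}

There is an absolute constant $q_0$ such that the next two theorems hold for every prime power $q\ge q_0$.

\begin{thm}\label{schemes}
For all $\ell\ne p$ and $P$ as above, the measures $\mu_{P,g}$ converge to a probability measure $\mu_P$ on $\mathcal E_P$, and for every $\mathcal H\in\mathcal E_P$,
$$\lim_{g\to\infty}\Prob_{A\in\mathcal A_g}\big(G_P(A)\cong\mathcal H\big)=\mu_P(\mathcal H).$$
If $\ell$ is odd, then also $\lim_{g\to\infty}\E_{A\in\mathcal A_g}\#\Sur(G_P(A),\mathcal H)=1$.
\end{thm}

For $\ell\nmid q-1$, including $\ell=p$, put $\mu_\ell=m_{\mathrm{CL}}$. For $\ell\mid q-1$ let $\mu_\ell$ be the law of the underlying group under $\mu_{t-1}$.

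\begin{thm}\label{groups}
Let $A\in\mathcal A_g$ be random and let $g\to\infty$.
\begin{itemize}
\item[(a)] For any finite set of primes $\ell$, the groups $A(\F_q)_\ell$ converge in law to independent groups with laws $\mu_\ell$.
\item[(b)] The probability that $A(\F_q)$ is cyclic tends to $\prod_\ell\mu_\ell(\text{cyclic groups})$.
\item[(c)] Let $a\in A(\F_q)$ be a uniformly random point, and let $G$ be a finite abelian group of order prime to $q-1$. The probability that the prime-to-$(q-1)$ part of $A(\F_q)/\langle a\rangle$ is isomorphic to $G$ tends to
$$\frac1{\#G\cdot\#\Aut(G)}\prod_{\ell\nmid q-1}\prod_{i\ge2}(1-\ell^{-i}).$$
\end{itemize}
\end{thm}

Apart from the factors at primes dividing $2(q-1)$, the products in (b) and (c) are the constants $0.9775\ldots$ and $0.7544\ldots$ of Cohen and Lenstra. We do not compute $q_0$. Our method uses the whole of each isogeny class, and it does not settle the conjecture for Jacobians.

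The starting point is a product formula for the size of an isogeny class, of the kind found by Gekeler \cite{Gek} and by Achter, Altu\u{g}, Garcia and Gordon \cite{AAGG}. Ma, Yap, Achter and Gordon \cite{MYAG} have counted abelian varieties of given trace in terms of such local densities, with $g$ fixed and $p\to\infty$. Three difficulties arise when $g$ grows instead. The local factors are orbital integrals on groups of unbounded rank. The leading coefficients of a Weil polynomial are not equidistributed in congruence classes. Finally, the product is essentially the value at $1$ of an $L$-function of unbounded degree.

\subsection{Plan of the paper}
\begin{itemize}
\item In \S2 we bound the local factors uniformly in the rank.
\item In \S3 we derive the product formula in the form we need.
\item In \S4 we show that the archimedean factor barely changes when the last $g/4$ coefficients are perturbed at random.
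\item In \S5 and \S6 we use this randomness to control the Euler product.
\item In \S7 we deduce the theorems.
\end{itemize}
The letter $C$ denotes absolute constants, which may change from line to line. From \S3 on, $q$ exceeds a large absolute constant and $g$ is large in terms of $q$. The symbols $O$, $\ll$ and $o(1)$ may depend on $q$ and on the statistic being averaged.

\section{Local densities}

\subsection{Summary}
We define the local factor $\nu(h)$ and bound it in terms of the multiplicity of $h$ alone. Marking a vector in a lattice, as in Yun's work \cite{Yun}, expresses $\nu(h)$ as the integral of a function $r(h,Q)$ which is symmetric in $h$ and $Q$. Exchanging $h$ and $Q$ leads to a recursive inequality, which we solve with Serre's mass formula.

\subsection{Symplectic lattices}

A \emph{point} is a maximal ideal $\n\subset\Z[x]$. We write $\ell$ for its residue characteristic and $N=\ell^{\deg\n}$ for its norm. It is \emph{ramified} if $x^2-4q\in\n$. Put $\n_0=(p,x)$, and fix a point $\n\ne\n_0$.

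The completion of $\Z[x]$ at $\n$ is $\OO=\OO_\n=W[[y]]$, where $W$ is unramified over $\Z_\ell$ and $y=x-\tau$ with $\tau\in W$. If $\n$ is ramified then $\ell\ne p$, and we take $\tau^2=4q$ for odd $\ell$ and $\tau=0$ for $\ell=2$.

Call $h\in\OO$ \emph{admissible} if it is squarefree and coprime to $\ell(x^2-4q)$. Up to a unit it is then a Weierstrass polynomial, say of degree $m(h)$, with roots $y_i$. Let $e(h)=e_\n(h)$ be the largest $e$ with $h\in\n^e$. Normalizing $v(\ell)=1$, we have
\begin{equation}\label{mult}
e(h)=\sum_i\min(1,v(y_i))\le m(h).
\end{equation}

Put $R^+=\OO/(h)$ and $R=R^+[F]/(F^2-xF+q)$, with the involution $\bar F=V=x-F$. Inverting $\ell$ gives \'etale algebras $K^+\subset K$. Let $T$ be the kernel of $\Nm:K^\times\to K^{+\times}$. Give $K$ and $K^+$ the additive Haar measures for which $R$ and $R^+$ have volume $1$. Give $T$ the Haar measure for which
$$\int_Kf=\int_{\Nm K^\times}\int_Tf(at)\,dt\,d(\Nm a).$$

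For $\beta\in K^{+\times}$, a fractional $R$-ideal $\Lambda$ is \emph{$\beta$-self-dual} if $\Lambda=\{a\in K:\beta a\bar\Lambda\subset R\}$. Equivalently, it is unimodular for the alternating form
$$\psi_\beta(a,b)=\mathrm{Tr}_{K/\Q_\ell}\frac{\beta a\bar b}{(F-V)h'(x)}.$$
An element $a\in K^\times$ gives an isomorphism from $(\beta,\Lambda)$ to $(\beta/\Nm a,a\Lambda)$. There are finitely many isomorphism classes, and the automorphism groups are compact open subgroups of $T$. Define
$$\nu(h)=\nu_\n(h)=\sum_{(\beta,\Lambda)/\cong}\frac1{\vol\Aut(\Lambda)},$$
so that $\nu(h)=1$ if $h\notin\n$. Dividing the terms by $\nu(h)$ gives a probability measure on isomorphism classes, which we call the \emph{local law}.

\begin{thm}\label{local}
For every $q$, every $\n\neq\n_0$ and every admissible $h$,
$$1-1/N\le\nu_\n(h)\le\exp\big(Ce_\n(h)/N\big).$$
\end{thm}

Let $n$ be the $\Z_\ell$-rank of $R^+$. For $\ell\neq p$, the number $\nu(h)$ is the stable orbital integral at $F$ of the indicator of $\GSp^{(q)}_{2n}(\Z_\ell)$, multiplied by the square root of the absolute value of the Weyl discriminant. Here $\Sp_{2n}(\Z_\ell)$ has volume $1$, and $T$ has the measure $|\bigwedge d\log\chi_i|$ attached to a basis of its characters. Indeed, that measure is $|\disc R/\disc R^+|^{1/2}$ times ours.

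Call $\n$ \emph{split} if $F^2-xF+q$ has two distinct roots in its residue field. This always holds for $\ell=p$. In that case $\Lambda=M\oplus M^\vee$ for a fractional $R^+$-ideal $M$, and $\nu(h)$ is also the normalized orbital integral at $x$ of the indicator of $\mathrm{Mat}_n(\Z_\ell)$.

We use three standard properties of orbital integrals \cite{HC,Kot}.
\begin{itemize}
\item[(O1)] \emph{Boundedness and local constancy.} For fixed $\ell$ and $n$, $\nu(h)$ is bounded independently of $h$ and $q$. Orbital integrals of locally constant functions are locally constant in admissible $h$.
\item[(O2)] \emph{Parabolic descent.} If $h=h_1h_2$ and $F^2-xF+q$ has a root in $(\OO/h_2)[1/\ell]$, then $\nu(h)=\nu(h_1)\nu(h_2)$.
\item[(O3)] \emph{Weyl's integration formula.} Write the characteristic polynomial of a Haar random $F\in\GSp^{(q)}_{2g}(\Z_\ell)$ as $t^gh(t+q/t)$. Then $h$ has density proportional to $\prod_{\n\mid\ell}\nu_\n(h)$. Given $h$, the localizations of $\Z_\ell^{2g}$ at the points $\n$ are independent and follow the local laws. The same holds for a Haar random element of $\mathrm{Mat}_g(\Z_\ell)$ with characteristic polynomial $h$, using the split densities at every point.
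\end{itemize}

\subsection{A reciprocity law}

For coprime admissible $h$ and $Q$, let $r(h,Q)$ be the number of $Q$-self-dual fractional ideals of $R$ that contain $1$. We give $\OO$ its Haar probability measure.

\begin{lem}\label{recip}
We have $r(h,Q)=r(Q,h)$ and $\nu(h)=\int_\OO r(h,Q)\,dQ$. The lattices which are free over $R$ contribute at least $1-1/N$ to $\nu(h)$. If $h\in\n$, then
$$\nu(h)\le8\int_{m(Q)\le m(h),\ e(Q)\le e(h)}r(h,Q)\,dQ.$$
\end{lem}

\begin{proof}
A lattice counted by $r(h,Q)$ satisfies $R\subset\Lambda\subset Q^{-1}R$. The map $\Lambda\mapsto Q\Lambda/QR$ identifies these lattices with the ideals of $\OO[F]/(F^2-xF+q,h,Q)$ that equal the annihilator of their conjugate. This proves the symmetry.

A $\beta$-self-dual lattice $\Lambda$ has volume $|\beta|_{K^+}^{-1}$. If $a\in\Lambda\cap K^\times$, then $a^{-1}\Lambda$ contains $1$ and is $(\beta\Nm a)$-self-dual. Integrating over $a$ gives
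$$\sum_{\Lambda\bmod T}\frac{\vol\Lambda}{\vol\Aut(\Lambda)}=\int_{\Nm K^\times}r(h,\beta b)\,db=|\beta|_{K^+}^{-1}\int_{\beta\Nm K^\times}r(h,b)\,db,$$
where $r(h,b)=0$ for $b\notin R^+$. Summing over $\beta$ modulo norms proves the formula. The units $Q$ have measure $1-1/N$, and they give $\Lambda=R$.

For the last assertion, note that $r(h,Q+ch)=r(h,Q)$ for $c\in\OO$. Each of the conditions $m(Q+ch)\le m(h)$ and $e(Q+ch)\le e(h)$ fails for at most one class of $c$ modulo $\n$. If $m(h)=e(h)$, the first condition implies the second, and we lose only a factor $2$.

Suppose $m(h)>e(h)$. The quadratic form $a\mapsto\psi_\beta(a,Fa)$ on $\Lambda/\ell\Lambda$ has polar form $\psi_\beta(a,(F-V)b)$. If this vanished, then $(x^2-4q)/\ell^2$ would be integral. So $\n$ would be ramified with all $v(y_i)\ge1$, and \eqref{mult} would give $m(h)=e(h)$. Hence $\psi_\beta(a,Fa)=\psi_{\beta\Nm a}(1,F)$ is a unit for at least a quarter of all $a\in\Lambda$, and for these $\beta\Nm a\notin\ell R^+$. At the cost of a factor $4$ we may therefore restrict to $Q\notin(\ell,h)$. Then $m(Q+ch)<m(h)$ for every $c$, and the condition on $e$ costs a further factor $2$.
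\end{proof}

If $\n$ is unramified and $e(h)=1$, then $R^+$ is a discrete valuation ring and $R$ is maximal. Let $j$ be the valuation of $Q$ in $R^+$. Then $r(h,Q)$ is $j+1$ if $\n$ is split, and is the indicator that $j$ is even otherwise. So
\begin{equation}\label{simple}
\nu(h)=(1\mp1/N)^{-1},\quad\text{with the upper sign if $\n$ is split.}
\end{equation}

\subsection{Integration over branches}

A \emph{branch} $\alpha$ consists of a finite extension $E$ of $W[1/\ell]$, chosen from a set of representatives for the isomorphism classes, and an element $y_\alpha$ of the maximal ideal of $O_E$. Let $Q_\alpha$ be the characteristic polynomial of $y_\alpha$, and put $\deg\alpha=\deg Q_\alpha$. We use the measure $d\alpha=|\disc E|\,dy_\alpha/\#\Aut(E)$, where the discriminant, absolute value and automorphisms are taken relative to $W$.

Serre's mass formula \cite{Ser} says that $\sum|\disc E|/\#\Aut(E)=N^{1-n}$, the sum being over totally ramified $E$ of degree $n$. Applying it over each unramified extension gives
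\begin{equation}\label{serre}
\int_{\deg\alpha=n}d\alpha=N^{-n}\sum_{f\mid n}\frac1f\le nN^{-n}.
\end{equation}

Let $i(Q)$ be the index of $\OO/(Q)$ in its normalization. On an \'etale algebra $E$, the map sending an element to its characteristic polynomial $Q$ is generically $\#\Aut(E)$-to-one. Its Jacobian is $|\disc Q|^{1/2}|\disc E|^{1/2}=|\disc E|/i(Q)$. By Weierstrass preparation, every function $f\ge0$ of the ideal $(Q)$ therefore satisfies
\begin{equation}\label{branch}
\int_\OO f(Q)i(Q)\,dQ=\Big(1-\frac1N\Big)\sum_{b\ge0}\frac1{b!}\int f(Q_{\alpha_1}\cdots Q_{\alpha_b})\,d\alpha_1\cdots d\alpha_b.
\end{equation}

Call $\alpha$ \emph{split} if $F^2-xF+q$ has a root in $E$. Let $c(\alpha)$ be the index of $O_E[F]/(F^2-xF+q)$ in its normalization. Fix an admissible $h\in\n$, and put
$$a(\alpha)=\begin{cases}4c(\alpha)\big(1+2v_E(h(y_\alpha))\big)&\text{if $\alpha$ is split,}\\4c(\alpha)&\text{otherwise.}\end{cases}$$

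\begin{lem}\label{weights}
If $Q=\prod Q_{\alpha_j}$ is admissible and coprime to $h$, then $r(h,Q)\le i(Q)\nu(Q)\prod a(\alpha_j)$. The integral of $a$ over the nonsplit branches of degree $n$ is at most $CnN^{-n}$. Its integral over the split ones is at most $Cn^2e(h)N^{-n}$.
\end{lem}

\begin{proof}
We compute $r(Q,h)$, so that $R$, $K$ and $T$ now refer to $Q$. The $T$-orbit of a lattice $\Lambda\ni1$ contributes $\vol(T\cap\Lambda)/\vol\Aut(\Lambda)$. Since $\Lambda\subset h^{-1}O_K$, the set $T\cap\Lambda$ meets at most $\prod_{\text{split}}(1+2v_E(h(y_{\alpha_j})))$ cosets of the maximal compact subgroup of $T$. That subgroup has volume
$$\frac{\vol O_K^\times}{\vol\Nm O_K^\times}\le\frac{i(Q)^2\prod c(\alpha_j)}{i(Q)\prod\frac14}.$$
This proves the first assertion.

Fix $E$, with uniformizer $\varpi$, ramification index $e_E$ and residue field of size $N_E$. Let $y$ range over a coset of $\varpi^sO_E$ inside $\varpi O_E$. A root $y_i$ of $h$ with $v_E(y_i)<1$ has $v_E(y-y_i)=e_Ev(y_i)$. For any other root, $e_E\min(1,v(y_i))\ge1$ and the average of $v_E(y-y_i)$ is at most $s+2$. By \eqref{mult}, the average of $v_E(h(y))$ on the coset is at most $(s+2)e_Ee(h)$.

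We have $c(\alpha)=1$ unless $\n$ is ramified. Suppose $c(\alpha)\ge N_E^k$ with $k\ge1$. Then $(F-\lambda)/\varpi^k$ is integral for some $\lambda$ in a fixed set of representatives modulo $\varpi^k$. Taking the trace and norm gives
$$\lambda^2\equiv q\pmod{\varpi^k},\qquad x\equiv\lambda+q/\lambda\pmod{\varpi^{2k}}.$$
Two solutions of the first congruence agree up to sign modulo $\varpi^{\lceil k/2\rceil}$. So $y_\alpha$ lies in one of at most $2N_E^{\lfloor k/2\rfloor}$ cosets of $\varpi^{2k}O_E$, each of relative measure $N_E^{1-2k}$ in $\varpi O_E$. Now $\sum_{k\ge1}kN_E^{1-\lceil k/2\rceil}\le C$. Hence the average of $c(\alpha)$ over $\varpi O_E$ is at most $C$, and that of $c(\alpha)v_E(h(y_\alpha))$ is at most $Ce_Ee(h)$. We conclude by \eqref{serre}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

The lower bound is part of Lemma \ref{recip}. Let $h\in\n$, and write $m=m(h)$ and $e=e(h)$. Lemmas \ref{recip} and \ref{weights} and equation \eqref{branch} give
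\begin{equation}\label{master}
\nu(h)\le8\sum_{b\ge0}\frac1{b!}\int_{m(Q)\le m,\ e(Q)\le e}\nu(Q)\prod_{j=1}^ba(\alpha_j)\,d\alpha_j,\qquad Q=\prod Q_{\alpha_j}.
\end{equation}
The \emph{parts} of $Q$ are its split branches, taken separately, and the product of its nonsplit branches. By (O2), $\nu(Q)$ is the product of $\nu$ over the parts.

\emph{Step 1: bounded degree.} Let $M_m$ be the supremum of $\nu$ on admissible elements of degree at most $m$. It is finite by (O1). If some part of $Q$ has degree $m$, it is the only part. So \eqref{master} gives $M_m\le C_m(M_{m-1}^m+M_m/N)$, with $C_m$ depending only on $m$. We use this for $N>2C_m$, and (O1) for the remaining values of $N$. By induction, $M_m$ is bounded in terms of $m$ alone.

\emph{Step 2: arbitrary degree.} We prove by induction on $m\geq1$ that
\begin{equation}\label{ansatz}
\nu(h)\le\delta C_1^{e}(1.1)^{m},
\end{equation}
for absolute constants $\delta\le1$ and $C_1\ge2$ chosen below. Let $M<\infty$ be the supremum of the ratio of the left side to the right side in degree $m$. Suppose that $Q$ occurs in \eqref{master} and has $b'$ split branches. Since $e(Q)\le\min(e,m(Q))$, the inductive hypothesis gives
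$$\nu(Q)\le\max(1,M)\,\delta^{b'}(2C_1/3)^{e}(1.65)^{m(Q)}.$$
We insert this in \eqref{master}, drop the conditions on $Q$, and sum the exponential series using Lemma \ref{weights}. As $1.65<2\le N$, we find
$$\nu(h)\le C_2\max(1,M)(2C_1/3)^e\exp(C_2\delta e),$$
where $C_2\geq1$ is absolute and independent of $\delta$ and $C_1$. Choose $\delta$ with $\exp(C_2\delta)\le3/2$. Then
\begin{equation}\label{almost}
\nu(h)\le C_2\max(1,M)C_1^e.
\end{equation}
Next choose $m_0$ with $\delta(1.1)^{m_0}\ge2C_2$. Finally, use Step 1 to choose $C_1$ so that \eqref{ansatz} holds for $m<m_0$. For $m\ge m_0$, \eqref{almost} gives $M\le\frac12\max(1,M)$, so $M\le1$. This proves \eqref{ansatz}. Now \eqref{almost} gives $\nu(h)\le C_3^{e}$ in every degree, with $C_3=C_1C_2$.

\emph{Step 3: large norm.} Step 2 proves the theorem for $N\le2C_3$. For larger $N$ we use \eqref{master} without the factor $8$ and without the conditions on $Q$, as Lemma \ref{recip} allows. Since $\nu(Q)\le C_3^{m(Q)}$,
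$$\nu(h)\le\exp\Big(\sum_{n\ge1}Cn^2e\,(C_3/N)^n\Big)\le\exp(Ce/N).\qed$$

\section{The mass of an isogeny class}

A \emph{Weil polynomial} will mean a monic $h\in\Z[x]$, of degree $g$ unless stated otherwise, whose roots are distinct and lie in $(-2\sqrt q,2\sqrt q)$. Put
$$\tilde h(x)=q^{-g/2}h(\sqrt q\,x),\qquad\rho(h)=\big|\disc(\tilde h)\,\tilde h(2)\tilde h(-2)\big|^{1/2},$$
and $\Delta(h)=|\Res(h,x^2-4q)|$. For other monic $h$ put $\rho(h)=0$. Let $\W$ be the set of irreducible Weil polynomials. By Honda--Tate theory, the simple ordinary isogeny classes correspond to the $h\in\W$ with $h\notin\n_0$. The Frobenius polynomial is $t^gh(t+q/t)$.

For $h\in\W$ we now write $R^+=\Z[x]/(h)$ and $R=R^+[F]/(F^2-xF+q)$, with fraction fields $K^+$ and $K$. Let $\chi_h$ be the quadratic character of the CM extension $K/K^+$. Let $L_\n(h)$ be the product of its Euler factors at $s=1$ over the primes of $K^+$ above $\n$. Set $\nu_{\n_0}(h)=1_{h\notin\n_0}$, and define
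$$w(h)=L(1,\chi_h)\prod_\n\frac{\nu_\n(h)}{L_\n(h)},\qquad w_z(h)=\prod_{N\le z}\nu_\n(h).$$
By \eqref{simple}, almost all factors in the first product equal $1$. Put $w(h)=0$ for $h\notin\W$. Call $h\in\W$ \emph{good} if some prime $\ell>g^3$ divides $\Delta(h)$ exactly once and does not divide $\disc h$.

We use the theorems of Deligne \cite{Del} and Howe \cite[\S4]{How}. They identify the groupoid of principally polarized varieties in the class of $h$ with the groupoid of pairs $(\beta,\Lambda)$ modulo $K^\times$. Here $\Lambda$ is a $\beta$-self-dual fractional $R$-ideal, and $\beta\in K^{+\times}$ has prescribed signs at the real places. For $\ell\ne p$, $\Lambda\otimes\Z_\ell$ is $T_\ell A$, and $\psi_\beta$ is the Weil pairing for a suitable fixed generator of $\Z_\ell(1)$. The choice of generator is immaterial, because the matrix model is invariant under rescaling the form. The part of $\Lambda\otimes\Z_p$ on which $F$ is invertible is $T_pA$.

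Fix a finite set $\Sigma$ of points other than $\n_0$. A \emph{test function} is a function $\varphi$ of the isomorphism class of $(\Lambda_\n)_{\n\in\Sigma}$ with two properties. It depends only on the reduction of the lattices, their forms, $F$ and $V$ modulo a fixed integer. It also satisfies $0\le\varphi\le\kappa^{e_\Sigma}$ for some fixed $\kappa\geq1$, where $e_\Sigma=\sum_{\n\in\Sigma}e_\n(h)$. We write $\langle\varphi\rangle_h$ for its average under the product of the local laws.

\begin{prop}\label{mass}
There is a constant $c_{g,q}>0$ such that, for good $h$,
$$\sum_{A\in\mathcal A_g\text{ in the class of }h}\frac{\varphi(A)}{\#\Aut(A)}=c_{g,q}\,\rho(h)w(h)\langle\varphi\rangle_h.$$
For every $h\in\W$, and every nonnegative function $\varphi$ of finitely many $\Lambda_\n$, the left side is at most twice the right side.
\end{prop}

\begin{proof}
Bases of $R$ and $R^+$ define a gauge form on the norm one torus $T/\Q$. It induces the measures of \S2, and it gives $T(\R)$ the volume $(2\pi)^g(\disc(h)\Delta(h))^{-1/2}$. The Tamagawa number of $T$ is $2$ \cite{Ono}. So the pairs with a given class of $\beta$ modulo norms contribute
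$$\frac{2L(1,\chi_h)}{\vol T(\R)}\sum_{(\Lambda_\n)}\varphi(\Lambda)\prod_\n\frac1{L_\n(h)\vol\Aut(\Lambda_\n)},$$
where the sum is over adelic orbits of $\beta$-self-dual lattices.

By class field theory, the classes $\beta$ with the prescribed signs correspond to the families of local classes for which $\prod_{\fp\nmid\infty}\chi_{h,\fp}(\beta_\fp)$ has a prescribed value. We detect this condition by the factor $\frac12(1\pm\prod\chi_{h,\fp}(\beta_\fp))$. The first term gives the stated formula, and the second is no larger in absolute value.

If $h$ is good, there is a point $\n\notin\Sigma$ at which $R$ is the maximal order of a ramified quadratic extension of $\Q_\ell$. Each of the two local classes of $\beta$ has exactly one self-dual lattice there, with automorphism group the full local torus. So the second term vanishes.
\end{proof}

Put $Z=\sum_h\rho(h)$, and let $\mathbf P$ be the probability measure $\rho/Z$ on Weil polynomials. We must find the average of $w(h)\langle\varphi\rangle_h$ under $\mathbf P$.

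\section{Smoothing the archimedean factor}

Put $d=\lfloor g/4\rfloor$, $J=\lfloor q^{g/16}\rfloor$ and $B=J^2$. Identify $\Z^d$ with the integer polynomials of degree less than $d$. Let $u\in\Z^d$ be random, with law $\gamma(u)$ proportional to $\exp(-\pi|u|^2/B^2)$.

\begin{prop}\label{smooth}
Let $f$ be a real function on monic integer polynomials of degree $g$, with $\E f(h_0+u)^2\le M$ for every $h_0$. Then
$$\Big|\sum_h\mathbf P(h)f(h)-\sum_{h_0}\mathbf P(h_0)\,\E f(h_0+u)\Big|\le2^{-g}M^{1/2}.$$
\end{prop}

For monic $h$, write
$$\Pi_h(t)=t^g\tilde h(t+1/t)=1+a_1q^{-1/2}t+\dots+a_gq^{-g/2}t^g+\cdots.$$
The map $h\mapsto(a_1,\dots,a_g)$ is a bijection onto $\Z^g$. Let $p_k$ be the $k$-th power sum of the roots of $\Pi_h$, and put
$$\Psi(h)=g^{g/2}\exp\Big(-\sum_{k\le g}\frac{p_k^2}{16k}\Big).$$

\begin{lem}\label{major}
We have $Z\ge8^{-g}q^{g(g+1)/4}$ and $\sum_h\Psi(h)\le C^gZ$. Moreover $\rho(h)\le C^g\Psi(h+v)$ for every $v\in\Z^d$ with $|v|_1\le q^{g/4}$.
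\end{lem}

\begin{proof}
As in \cite{DH}, we perturb a Chebyshev polynomial. Write $\tilde h(2\cos\theta)=2\cos g\theta+f(\theta)$, where $f$ is a cosine polynomial of degree less than $g$. If $\|f\|_\infty\le1$, then $(-1)^j\tilde h\ge1$ at $\theta=j\pi/g$. So $h$ is a Weil polynomial, and the critical values of $\tilde h$ have absolute value at least $1$. Hence $\rho(h)\ge g^{g/2}$.

By Bernstein's inequality, it is enough that $|f|\le1/2$ at $8g$ equally spaced points. In the coordinates $a_kq^{-k/2}$, the sampling map has orthogonal columns of length at most $4\sqrt g$. Central sections of the unit cube have volume at least $1$ \cite{Vaa}. So the symmetric convex body $\|f\|_\infty\le1$ has volume at least $(4\sqrt g)^{-g}$. By van der Corput's form of Minkowski's theorem, it contains at least $(8\sqrt g)^{-g}q^{g(g+1)/4}$ lattice points. This gives the bound for $Z$.

By Newton's identities, $p_k+ka_kq^{-k/2}$ depends only on $a_1,\dots,a_{k-1}$. Summing over $a_g,\dots,a_1$ in turn gives
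$$\sum_h\Psi(h)\le g^{g/2}\prod_{k\le g}\frac{Cq^{k/2}}{\sqrt k}\le C^gZ.$$

Now let $h$ be a Weil polynomial, so that the roots $t_i$ of $\Pi_h$ lie on the unit circle. With $r=1-1/(2g)$ we have $r|t_i-t_j|^2\le|1-rt_i\bar t_j|^2$. Therefore
$$\rho(h)^4\le4^g\prod_{i\ne j}|t_i-t_j|\le C^gg^{2g}\prod_{i,j}|1-rt_i\bar t_j|=C^gg^{2g}\exp\Big(-\sum_{k\geq1}\frac{r^kp_k^2}k\Big).$$
Thus $\rho(h)\le C^gg^{g/2}\exp(-\sum_{k\le g}p_k^2/8k)$. It remains to show that adding $v$ changes each $p_k$ with $k\le g$ by at most $1/g$.

The difference $\Pi_{h+v}-\Pi_h$ is divisible by $t^{g-d}$, and its coefficients have total size at most $2^gq^{-g/8}$. The coefficients of $1/\Pi_h$ up to degree $d$ are at most $8^g$. Modulo $t^{g+1}$, the series $\log\Pi_h=-\sum p_kt^k/k$ changes by $(\Pi_{h+v}-\Pi_h)/\Pi_h$. So $p_k$ changes by at most $g16^gq^{-g/8}\le1/g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
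Fix $j<d$ and a line $h+\R x^j$. On this line $\disc(\tilde h)\tilde h(2)\tilde h(-2)$ is a polynomial of degree at most $2g$, and the condition on the roots can change only at its zeros. So $\rho$ is monotone on each of at most $Cg$ intervals. Its variation along $h+\Z x^j$ is thus at most $Cg$ times its maximum there. By Lemma \ref{major}, that maximum is at most $C^gq^{-g/4}\sum_{c\in\Z}\Psi(h+cx^j)$. Summing over lines gives
$$\sum_h|\rho(h+x^j)-\rho(h)|\le C^gq^{-g/4}Z.$$
Since $\E|u|_1\le gB$, it follows that $\|\rho-\rho*\gamma\|_1\le C^gq^{-g/8}Z$.

Lemma \ref{major} also gives $\rho\le C^g\,\Psi*\gamma$, so that $\sum(\rho+\rho*\gamma)f^2\le C^gZM$. By Cauchy--Schwarz, the quantity to be estimated is at most $C^gq^{-g/16}M^{1/2}$.
\end{proof}

\section{Moments of the Euler product}

In this section $h=h_0+u$, and all estimates are uniform in $h_0$. We compare $h$ with the \emph{Haar model}, in which the images of $h$ in the rings $\OO_\n$ are independent and uniform. In that model $\Prob(e_\n\ge j)=N^{-j(j+1)/2}$. We use the cutoffs
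$$z_0=g^{1/10},\qquad z_1=\exp(\sqrt g),\qquad z_2=J^{1/k},\qquad z_3=2^{g^2},$$
where $k$ is an absolute constant chosen in Lemma \ref{ranges}.

\subsection{Equidistribution}

Call an ideal of $\Z[x]$ \emph{small} if it contains a monic polynomial of degree $d$ and a positive integer at most $J$.

\begin{lem}\label{equi}
\emph{(a)} If $\fa$ is small, each class modulo $\fa$ has probability $(1+O(\exp(-J)))/N\fa$.

\emph{(b)} Let $c_\n\in[-1,1]$ be indexed by the points of degree one with $N\le z_3$. The first two moments of $\sum c_\n1_{h\in\n}/N$ differ from those in the Haar model by $O(g^4/J)$.
\end{lem}

\begin{proof}
We use Poisson summation, as in the theory of the smoothing parameter \cite{MR}. Let $\fa$ have finite index and contain a monic polynomial of degree $d$. The lattice $\fa\cap\Z^d$ has index $N\fa$. Let $\varepsilon_B(\fa)$ be the sum of $\exp(-\pi B^2|\theta|^2)$ over the nonzero vectors $\theta$ of its dual lattice. Then each class has probability within $2\varepsilon_B(\fa)/N\fa$ of $1/N\fa$. If $\fa$ contains $M\le J$, the dual lattice lies in $M^{-1}\Z^d$. This proves (a).

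A decreasing function $f\geq0$ satisfies $\sum_{n\ge1}f(n)\le J^{-1}\sum_{n\ge1}f(n/J)$. We apply this on each ray of the dual lattice, and then use Poisson summation again:
$$\frac{\varepsilon_B(\fa)}{N\fa}\le\frac{\varepsilon_J(\fa)}{J\,N\fa}\le J^{-d-1}\sum_{v\in\fa\cap\Z^d}\exp(-\pi|v|^2/J^2).$$
Taking $\fa=\n\cap\n'$, we see that the error in the second moment is at most
$$2J^{-d-1}\sum_{v\in\Z^d}\exp(-\pi|v|^2/J^2)\Big(\sum_{\n\ni v}\frac1N\Big)^2,$$
with $\n$ restricted as in (b). For $v\ne0$ the inner sum is $O(g\log g+\log|v|)$, since $v$ has at most $d$ roots modulo each prime that does not divide it. The term $v=0$ is at most $2z_3^2J^{-d-1}\le2/J$. The first moment is treated in the same way.
\end{proof}

\subsection{Pointwise estimates}

Let $h\in\W$. Then $\log|\disc K|\le Cg^2\log q$. Positivity in the Hadamard product of $\zeta_{K^+}$ gives Stark's inequality \cite{Sta}:
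\begin{equation}\label{stark}
\sum_{\fp\subset O_{K^+}}\frac{\log N\fp}{N\fp^{1+\sigma}}\le\frac1\sigma+Cg^2\log q\qquad(0<\sigma\le1).
\end{equation}

Only $O(g^2)$ primes divide $\disc(h)\Delta(h)$, and $\sum_{\n\mid\ell}e_\n\deg\n\le g$ for every $\ell$. It follows that
\begin{equation}\label{negligible}
\sum_{N>g^{10}}{}'\ \frac{e_\n}N+\sum_{N>g^{10}}\frac{e_\n}{N^2}=o(1),
\end{equation}
where $\sum'$ runs over the points which have degree at least two or lie above a divisor of $\disc(h)\Delta(h)$. The same estimate holds for the corresponding sums over primes of $K^+$.

\begin{lem}\label{pointwise}
For $h\in\W$ and $z\ge g^{10}$, we have $w(h)\le\exp(C+Cg^2\log q/\log z)\,w_z(h)$.
\end{lem}

\begin{proof}
Put $\sigma=1/\log z$. By its Hadamard product, the completed $L$-function is increasing on $[1,\infty)$. So $L(1,\chi_h)\le\exp(C\sigma g^2\log q)L(1+\sigma,\chi_h)$. The logarithms of $L(1+\sigma,\chi_h)$ and of $\prod_{N\fp\le z}(1-\chi_h(\fp)/N\fp)^{-1}$ differ by at most $C\sigma$ times the left side of \eqref{stark}. Now use Theorem \ref{local}, \eqref{simple} and \eqref{negligible}.
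\end{proof}

Taking $z=z_2$ gives $w\le C^gw_{z_2}\le\exp(O(g\log g))$.

\subsection{Four ranges of primes}

Put $H=\lceil g^{2/3}\rceil$, and let $\Omega$ be the event that $e_\n\ge H$ for some point with $N\le g^{10}$. By Lemma \ref{equi}(a), $\Prob(\Omega)\le\exp(-g^{4/3}/4)$. Define
$$e^*_\n=\begin{cases}\min(e_\n,H)&\text{if }N\le g^{10},\\\min(e_\n,1)&\text{if $N>g^{10}$ is prime},\\0&\text{otherwise.}\end{cases}$$

For $\n=(\ell,x-\tau)$ with $\ell\nmid2q$, let $\chi(\n)$ be the Legendre symbol of $\tau^2-4q$. For all other points put $\chi(\n)=0$. Set $\xi_\n=\chi(\n)1_{h\in\n}/N$. For $N>g^{10}$ put $\eta_\n=0$. For $N\le g^{10}$, put $\eta_\n=C/N^2$ if $e_\n=1$ and $\chi(\n)\ne0$, and $\eta_\n=Ce^*_\n/N$ otherwise.

Let $h\in\W\setminus\Omega$. By Theorem \ref{local}, \eqref{simple} and \eqref{negligible},
\begin{equation}\label{logs}
\Big|\sum(\log\nu_\n(h)-\xi_\n)\Big|\le\sum\eta_\n+o(1),
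\end{equation}
uniformly over finite sets of points other than $\n_0$. Put
$$\Theta(z,z')=\sum_{z<N\le z'}(\xi_\n+\eta_\n),\qquad S(z)=\sum_{z<N\le z_3}\xi_\n,\qquad U=\sum_{N\le z_2}\frac{e^*_\n}N.$$

For $\ell\nmid2q$ we have $\sum_{\n\mid\ell}\chi(\n)=-1$. There are at most $N$ points of norm $N$, and at most two ramified points above each prime. So in the Haar model
\begin{equation}\label{model}
\sum_{z<N\le z'}\E\xi_\n\ll\frac1z,\qquad\sum_{N>z}\E\eta_\n\ll\frac1{\sqrt z},\qquad\sum_{N>z}\E\Big[\frac{e_\n^2}{N^2}\kappa^{e_\n}\Big]\ll_\kappa\frac1z.
\end{equation}
Since $|\xi_\n|+\eta_\n\le Ce_\n/N$, we may expand each exponential to second order and use independence. This gives, for every fixed $A$,
\begin{equation}\label{modelexp}
\E\exp\big(A\sqrt z\,|\Theta(z,z')|\big)\ll_A1\quad\text{in the Haar model.}
\end{equation}

\begin{lem}\label{ranges}
Let $A$ be an absolute constant. For a suitable absolute $k$, the following hold for $h=h_0+u$.
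\begin{itemize}
\item[(a)] The variables $\exp\Theta(1,z_0)$ and $\kappa^{e_\Sigma}1_{h\notin\Omega}$ have bounded moments of every fixed order.
\item[(b)] $\Prob(\Theta(z_0,z_1)>1)\ll\exp(-g^{1/25})$.
\item[(c)] $\E S(z)^2\ll1/z+g^4/J$ for all $z\geq1$.
\item[(d)] $\E\exp(AU)\le\exp(g^{1/100})$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The ideal $\prod_{N\le z_0}\n^H$ is small, by the Chinese remainder theorem. Apply Lemma \ref{equi}(a) and \eqref{modelexp}.

(b) Let $j=2\lceil g^{1/25}\rceil$. Each term in the expansion of $\Theta(z_0,z_1)^j$ depends only on $h$ modulo a small ideal. So the $j$-th moment agrees with that of the Haar model up to $O(\exp(-J/2))$. By \eqref{modelexp} it is $O(j!\,z_0^{-j/2})=O(\exp(-j))$.

(c) This follows from Lemma \ref{equi}(b) and \eqref{model}.

(d) Write $U=\sum_{\ell\le z_2}n_\ell/\ell$, where $n_\ell\le\sum_{\n\mid\ell}e^*_\n$. Divide the primes into $k$ sets, each with $\sum1/\ell\le2(\log g)/k$. Put $s=2A(\log g)/k$. By convexity, it is enough to bound $\E\exp(s\sum_in_{\ell_i})$ for distinct primes $\ell_1,\dots,\ell_k\le z_2$.

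Count the points above $\ell_i$ with multiplicities $e^*_\n$. They have total degree at most $g$, and each has degree $O(\log g)$. So they can be divided into five families of total degree at most $d$. Choosing the most numerous family for each $i$, we obtain a small ideal $\prod\n^{j_\n}$ which contains $h$ and satisfies $\sum_in_{\ell_i}\le5\sum j_\n$. We sum over the possible ideals. By Lemma \ref{equi}(a), the expectation is at most
$$2\prod_\n\sum_{j\ge0}\exp(5sj)N^{-j(j+1)/2},$$
where $\n$ runs over the points above the $\ell_i$ whose norm is prime or at most $g^{10}$. The logarithm of each factor is $O((1+s)^2\exp(5s)/N)$, and $\sum1/N\ll\log g$. For $k\ge2000A$ we have $\exp(5s)\le g^{1/200}$, and (d) follows.
\end{proof}

\begin{prop}\label{second}
We have $\E(w(h)\kappa^{e_\Sigma})^2\ll1$. Consequently $w(h)\langle\varphi\rangle_h$ is uniformly integrable under $\mathbf P$, for every test function $\varphi$.
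\end{prop}

\begin{proof}
The event $\Omega$ contributes $o(1)$, since $w\kappa^{e_\Sigma}\le\exp(O(g\log g))$. Outside $\Omega$, Lemma \ref{pointwise} and \eqref{logs} give three bounds:
$$w\ll\exp\big(\Theta(1,z_1)+S(z_1)\big),\quad w\ll\exp\big(C_4U+S(z_2)\big),\quad w\le C^g\exp(C_4U).$$
Here $C_4$ is absolute and independent of $k$. We apply Lemma \ref{ranges} with $A=8C_4$.

Where $\Theta(z_0,z_1)\le1$ and $|S(z_1)|\le1$, the first bound and part (a) give a contribution $O(1)$. The complementary event has probability $O(\exp(-g^{1/25}))$ by (b) and (c). On the part of it where $|S(z_2)|\le1$, we use the second bound. By H\"older's inequality with (a) and (d), this part contributes $O(\exp(g^{1/100}-g^{1/25}/2))$.

Finally, the event $|S(z_2)|>1$ has probability $O(1/z_2)$. By the third bound and H\"older's inequality, it contributes
$$O\big(C^{g}\exp(g^{1/100})\,q^{-g/(32k)}\big).$$
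Since $C$ and $k$ are absolute, this is $o(1)$ once $q$ exceeds an absolute constant.

For the last assertion, put $f=w\kappa^{e_\Sigma}$ and apply Proposition \ref{smooth} to $f1_{f>M}$. Its average under $\mathbf P$ is $O(1/M)+O(2^{-g})$.
\end{proof}

\section{Large primes}

We now show that the Euler product can be truncated for most $h$.

\begin{prop}\label{truncate}
Under $\mathbf P$, the polynomial $h$ is good with probability $1-o(1)$. For every $\epsilon>0$,
$$\lim_{z\to\infty}\limsup_{g\to\infty}\mathbf P\big(|w-w_z|>\epsilon w_z\big)=0.$$
\end{prop}

By Proposition \ref{smooth}, we may bound the probability of any event by working with $h=h_0+u$. We do so without further comment.

\subsection{Good polynomials}

\begin{lem}\label{good}
Under $\mathbf P$, $h$ is good with probability $1-o(1)$.
\end{lem}

\begin{proof}
By Newton's identities there are at most $C^jq^{j(j+1)/4}$ Weil polynomials of degree $j$. By Lemma \ref{major}, the probability that $h$ has a factor of degree $j\le g/2$ is therefore at most $(Cg)^{g/2}q^{-j(g-j)/2}$. This is negligible for $j\ge\log g$. There are $\exp(O(\log^2g))$ possible factors of smaller degree. Each divides $h$ with probability $O(1/J)$, by Lemma \ref{equi}(a). So $h$ is irreducible with probability $1-o(1)$.

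Consider the primes $\ell\in(g^3,z_1]$ for which $4q$ has a square root $\tau$ modulo $\ell$. The event that $\ell$ divides $\Delta(h)$ exactly once depends on $h$ modulo $(\ell^2,x^2-4q)$. By Lemma \ref{equi}(a), it has probability at least $1/\ell$, and these events are pairwise independent up to a negligible error. Since $\sum1/\ell\to\infty$, one of them occurs with probability $1-o(1)$.

Suppose that $h\equiv(x-\tau)h_1\pmod\ell$ with $h_1(-\tau)\not\equiv0$. Then $h+c(x^2-4q)$ is squarefree modulo $\ell$, unless $-c$ is a critical value of $h_1/(x+\tau)$ or its value at $\tau$. This excludes at most $g$ values of $c$. Now $u$ is almost uniform modulo $\ell$. So the probability that $\ell$ divides $\Delta(h)$ exactly once and also divides $\disc h$ is $O(g/\ell^2)$. The sum over $\ell>g^3$ is $o(1)$.
\end{proof}

Let $\pi_h$ be the representation of $\mathrm{Gal}(\overline\Q/\Q)$ induced from $\chi_h$. It acts by signed permutation matrices of size $g$. Write $L(s,\chi_h)=\sum\lambda_h(n)n^{-s}$.

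\begin{lem}\label{distinct}
If $h$ is good, then $\pi_h$ is absolutely irreducible, and $\pi_{h'}\cong\pi_h$ for at most $\exp(O(g))$ good $h'$.
\end{lem}

\begin{proof}
Inertia at the prime in the definition of a good polynomial acts by changing one sign. The image of $\pi_h$ permutes the axes transitively, so it contains all sign changes. This gives irreducibility.

The image contains at most $g^2$ reflections. If $\pi_{h'}\cong\pi_h$, then $\Q[x]/(h')$ is the fixed field of the stabilizer of the $(-1)$-eigenline of one of them. A totally real field of degree $g$ contains $\exp(O(g))$ integers with all conjugates in $[-2\sqrt q,2\sqrt q]$, since distinct integers differ by at least $1$ in some embedding.
\end{proof}

\subsection{A large sieve estimate}

The next argument is the usual one by duality and Rankin--Selberg convolution, as in \cite{DK}. We need to keep track of the degree. Call a good $h$ \emph{typical} if $\sum_{\ell\le z_3}|\lambda_h(\ell)|/\ell\le\sqrt g$.

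\begin{lem}\label{sieve}
Let $z_3\le z\le\exp(g^5)$, and let $b_\ell$ be real numbers with $|b_\ell|\le1/\ell$. The set $\mathcal B$ of typical $h$ with $|\sum_{z<\ell\le z^2}b_\ell\lambda_h(\ell)|>1/g$ has at most $\exp(O(g^{3/2}\log g))$ elements.
\end{lem}

\begin{proof}
Put $j=\lceil g^{7/2}/\log z\rceil\le2g^{3/2}$ and $X=z^j$. Let $n$ run over products of $j$ distinct primes from $(z,z^2]$, and put $b_n=\prod_{\ell\mid n}b_\ell$. In the $j$-th power of our sum, the terms with a repeated prime contribute at most $j^2g^2(Cg)^j/z$. So for $h\in\mathcal B$ there is a sign $\epsilon_h$ with
$$\epsilon_h\sum_nb_n\lambda_h(n)\ge\delta:=\frac1{2g^jj!}.$$
These $n$ lie in $(X,X^2]$. The weight $\omega(n)=\exp(-n/X^2)-\exp(-2n/X)$ is positive, and it is bounded below on that interval. By Cauchy--Schwarz,
\begin{equation}\label{dual}
(\delta\,\#\mathcal B)^2\ll\log X\sum_{h,h'\in\mathcal B}|I(h,h')|,\quad I(h,h')=\sum_{n\text{ squarefree}}\frac{\lambda_h(n)\lambda_{h'}(n)\omega(n)}n.
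\end{equation}

Suppose $\pi_h\cong\pi_{h'}$. We have $\omega(n)\ll n^{-1/\log X}$ and $|\lambda_h(\ell)|\le g$, so
$$I(h,h')\ll\exp\Big(g\sum_\ell|\lambda_h(\ell)|\ell^{-1-1/\log X}\Big).$$
By \eqref{stark}, each range $(z',z'^2]$ with $z'\ge z_3$ contributes $O(1)$ to the inner sum, and so do the primes above $X$. As $h$ is typical, $I(h,h')\le\exp(O(g^{3/2}))$.

Suppose $\pi_h\not\cong\pi_{h'}$. By Mackey's formula and Lemma \ref{distinct}, $L(s,\pi_h\otimes\pi_{h'})$ is a product of $L$-functions of nontrivial Hecke characters. It is therefore entire. It has degree $g^2$ and conductor $\exp(O(g^3))$. The convexity bound \cite{Rad} shows that it is at most $\exp(O(g^3))(2+|s|)^{g^2}$ for $\Re s\ge3/4$.

The series $\prod_\ell(1+\lambda_h(\ell)\lambda_{h'}(\ell)\ell^{-s})$ is this $L$-function times an Euler product. For $\Re s\ge3/4$, every factor of that product has absolute value at most $\exp(2g^2\ell^{-3/4})$. For unramified $\ell>Cg^{8/3}$ the factor is $1+O(g^4\ell^{-3/2})$. There are $O(g^2)$ ramified primes, so the product is holomorphic and at most $\exp(O(g^{8/3}))$.

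The Mellin transform of $\omega$ is $\Gamma(s)(X^{2s}-(X/2)^s)$, which has no pole at $0$. Moving the contour to $\Re s=-1/4$ gives
$$|I(h,h')|\le\exp(O(g^3))X^{-1/4}\le\exp(-g^3).$$

By Lemma \ref{distinct}, \eqref{dual} now gives
$$\delta^2\#\mathcal B\ll g^5\big(\exp(O(g^{3/2}))+\exp(-g^3)\#\mathcal B\big).$$
The lemma follows, since $\log(1/\delta)\ll g^{3/2}\log g$.
\end{proof}

\subsection{Proof of Proposition \ref{truncate}}

For $h\in\W\setminus\Omega$ we have $\sum_{\ell\le z_3}|\lambda_h(\ell)|/\ell\le\sum_{N\le z_3}e^*_\n/N+o(1)$. The right side has mean $O(\log g)$ by Lemma \ref{equi}. Together with Lemma \ref{good}, this shows that $h$ is typical with probability $1-o(1)$.

Put $\sigma=g^{-4}$. Apply Lemma \ref{sieve} to $O(\log g)$ ranges covering $(z_3,\exp(g^5)]$, with $b_\ell=\ell^{-1-\sigma}$ and with $b_\ell=\sigma\ell^{-1-\sigma}\log\ell$. Larger primes contribute $o(1)$ to the resulting sums. Each value of $u$ has probability at most $B^{-d}\le2^{-g^2}$. So with probability $1-o(1)$,
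$$\sum_{\ell>z_3}\frac{\lambda_h(\ell)}{\ell^{1+\sigma}}=o(1),\qquad\sigma\sum_{\ell>z_3}\frac{\lambda_h(\ell)\log\ell}{\ell^{1+\sigma}}=o(1).$$
By \eqref{stark} we also have $\sigma\sum_{N\fp\le z_3}(\log N\fp)/N\fp=o(1)$. Let $\widehat L$ be the completed $L$-function of $\chi_h$. It follows that
$$L(1+\sigma,\chi_h)\sim\prod_{N\fp\le z_3}\Big(1-\frac{\chi_h(\fp)}{N\fp}\Big)^{-1},\qquad\sigma\frac{\widehat L'}{\widehat L}(1+\sigma)=o(1).$$

Every zero $s_0$ of $\widehat L$ satisfies
$$1\ge\frac{|1-s_0|^2}{|1+\sigma-s_0|^2}\ge1-2\sigma\,\Re\frac1{1+\sigma-s_0}.$$
Multiplying over the zeros gives
$$1\ge\frac{\widehat L(1)^2}{\widehat L(1+\sigma)^2}\ge1-2\sigma\frac{\widehat L'}{\widehat L}(1+\sigma)=1-o(1).$$
Hence $L(1,\chi_h)\sim L(1+\sigma,\chi_h)$, and \eqref{negligible} gives $w=(1+o(1))w_{z_3}$.

Finally, fix $z\ge p$. By \eqref{logs}, the product of the $\nu_\n$ over $z<N\le z_3$ has logarithm at most $|S(z)|+\sum_{N>z}\eta_\n+o(1)$ in absolute value. By Lemma \ref{ranges}(c), Lemma \ref{equi}(a) and \eqref{model}, this has mean $O(z^{-1/2})+o(1)$.\qed

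\section{Applications}

\subsection{Comparison with random matrices}

For a test function $\varphi$, put
$$\mathbf m(\varphi)=\frac{\int\langle\varphi\rangle_h\prod_{\n\in\Sigma}\nu_\n(h)\,dh}{\int\prod_{\n\in\Sigma}\nu_\n(h)\,dh},$$
where both integrals are over $\prod_{\n\in\Sigma}\OO_\n$. They converge by Theorem \ref{local}. Thus $\mathbf m$ is the expectation for a probability measure under which the lattices $\Lambda_\n$ are independent.

\begin{thm}\label{limit}
For every test function $\varphi$, we have $\E_{A\in\mathcal A_g}\varphi(A)\to\mathbf m(\varphi)$. If $\Sigma$ lies above one prime $\ell\ne p$, the average of $\varphi$ over $\GSp^{(q)}_{2g}(\Z_\ell)$ has the same limit. If $\Sigma$ consists of split points above one prime $\ell$, so does its average over $\mathrm{Mat}_g(\Z_\ell)$.
\end{thm}

\begin{proof}
By Proposition \ref{smooth} and Lemma \ref{equi}(a), the law of $h$ under $\mathbf P$ converges weakly to Haar measure on any finite product of the rings $\OO_\n$. By (O1), $w_z\langle\varphi\rangle_h$ is continuous almost everywhere. So for fixed $z$ it converges in law to its value in the Haar model.

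In that model, \eqref{model} shows that $w_z$ converges almost surely to a limit $w_\infty$, which is positive when $h\notin\n_0$. (Here we use $\eta_\n$ without the truncations at $H$ and $g^{10}$; the estimates are unchanged.) Propositions \ref{second} and \ref{truncate} now give
$$\sum_h\mathbf P(h)w(h)\langle\varphi\rangle_h\longrightarrow\E\big[w_\infty\langle\varphi\rangle_h\big]=\mathbf m(\varphi)\,\E w_\infty.$$
The last equality holds by independence, and $0<\E w_\infty<\infty$. By uniform integrability, the polynomials which are not good contribute $o(1)$. We apply Proposition \ref{mass} and divide by the case $\varphi=1$. This proves the first assertion.

For the others we use (O3). Let $h$ be uniform among the monic polynomials of degree $g$ over $\Z_\ell$. It is uniform modulo any fixed ideal of finite index once $g$ is large. For every $g$, it lies in such an ideal $\fa$ with probability at most $1/N\fa$. So Theorem \ref{local} bounds the second moment of $\langle\varphi\rangle_h\prod_{\n\mid\ell}\nu_\n(h)$ by a convergent product $\prod_{\n\mid\ell}(1+O(N^{-2}))$. It also shows that the factors with $N>z$ have product tending to $1$ in probability as $z\to\infty$, uniformly in $g$. We conclude as before. In the case of $\mathrm{Mat}_g(\Z_\ell)$, the split density depends only on $\OO_\n$ and $h$, and it satisfies Theorem \ref{local} at every point: take $q=\ell$, and translate $x$ if necessary.
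\end{proof}

\subsection{\'Etale group schemes}

\begin{proof}[Proof of Theorem \ref{schemes}]
Let $\Sigma$ be the finite set of points above $\ell$ at which $\Res_t(P(t),t^2-xt+q)$ vanishes. Then $G_P(A)$ depends only on $(\Lambda_\n)_{\n\in\Sigma}$, and the indicator of $G_P(A)\cong\mathcal H$ is a test function. By Theorem \ref{limit}, its average and $\mu_{P,g}(\mathcal H)$ have a common limit $\mu_P(\mathcal H)$. Almost every $h\in\OO_\n$ is coprime to the resultant, so the cokernel is almost surely finite under $\mathbf m$. Hence $\mu_P$ is a probability measure.

The lattice $\Lambda_\n$ is a maximal Cohen--Macaulay module of rank two over a ring of multiplicity $e_\n$. It is therefore generated by $2e_\n$ elements. So $\#\Sur(G_P(A),\mathcal H)\le(\#\mathcal H)^{2e_\Sigma}$, and this too is a test function. For odd $\ell$, its average over $\GSp^{(q)}_{2g}(\Z_\ell)$ equals $1$ for all large $g$, by \cite[Theorem 3.1]{LT1}.
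\end{proof}

\subsection{Groups of rational points}

\begin{proof}[Proof of Theorem \ref{groups}]
Put $\n_\ell=(\ell,x-q-1)$. Since $(F-1)(V-1)=q+1-x$, we have $A(\F_q)_\ell\cong\Lambda_{\n_\ell}/(F-1)\Lambda_{\n_\ell}$. Theorem \ref{limit} gives convergence in law and independence, and it identifies the limit when $\ell\mid q-1$.

If $\ell\nmid q-1$, then $\n_\ell$ is split. The group is $M/(x-q-1)M$, where $M$ is the summand on which $F-1$ is topologically nilpotent. By Theorem \ref{limit}, its limit law is that of the cokernel of a large Haar random matrix over $\Z_\ell$. This is $m_{\mathrm{CL}}$ \cite{FW}, and (a) follows.

For (b) and (c), say that $\ell$ \emph{fails} if the $\ell$-component of $a$ does not generate $A(\F_q)_\ell$. We claim that
\begin{equation}\label{tail}
\lim_{z\to\infty}\limsup_{g\to\infty}\Prob(\text{some $\ell>z$ fails})=0.
\end{equation}
Failure requires $h\in\n_\ell$. If $\Lambda_{\n_\ell}$ is free over $R$, the group is cyclic and $\ell$ fails with probability at most $1/\ell$. By Lemma \ref{recip} and Theorem \ref{local}, the local law gives the other lattices probability at most $Ce_{\n_\ell}/\ell$. So the upper bound in Proposition \ref{mass} shows that the probability in \eqref{tail} is
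$$\ll\sum_h\mathbf P(h)\,w(h)\min\Big(1,\sum_{\ell>z}\frac{e_{\n_\ell}(h)}\ell\Big).$$
Only $O(g)$ primes divide $h(q+1)$, so those above $g^{10}$ contribute $o(1)$ to the inner sum. By Lemma \ref{equi}(a), $\sum_{z<\ell\le g^{10}}e^*_{\n_\ell}/\ell$ has mean $O(1/z)$ for $h=h_0+u$. Hence the inner sum tends to $0$ in probability under $\mathbf P$, as $g\to\infty$ and then $z\to\infty$. Since $w$ is uniformly integrable, this proves \eqref{tail}.

If no $\ell>z$ fails, the events in (b) and (c) depend only on the primes up to $z$. The quotient of an $m_{\mathrm{CL}}$-random group by a random element is isomorphic to $G$ with probability $\prod_{i\ge2}(1-\ell^{-i})/(\#G\cdot\#\Aut(G))$ \cite{CL}. Both statements now follow from (a) on letting $z\to\infty$.
\end{proof}

\end{document}
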